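# A fixed log-Gaussian prior is consistent and minimax optimal for Darcy's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard Bayesian model for Darcy's inverse problem puts a fixed Gaussian prior on the log-conductivity. Existing consistency theorems modify this model: they shrink the prior with the sample size $N$, truncate it, or bound it. We prove that the unmodified posterior is consistent for sufficiently smooth priors. For a suitable fixed Matérn prior and an $H^\alpha$ conductivity, it contracts at the rate $N^{-\alpha/(2\alpha+d+3)}$, with at most a factor $\sqrt{\log N}$ when the potential is degenerate. We show that this exponent is minimax on every smooth domain and every Sobolev ball. We also find the exact minimax rate in the nondegenerate case and in the worst degenerate case.

## 1. The problem and the results

Let $d\ge2$, and let $O\subset\mathbb R^d$ be a smooth bounded domain of volume one. Let $g\in C^\infty(\bar O)$ satisfy $g\ge g_0>0$. For a conductivity $f=e^\theta$, let $u_\theta$ solve
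$$\operatorname{div}(f\nabla u_\theta)=g\ \text{ in }O,\qquad u_\theta=0\ \text{ on }\partial O .$$
We observe $(X_i,Y_i)_{i\le N}$ with $Y_i=u_{\theta_0}(X_i)+\varepsilon_i$. The $X_i$ are uniform on $O$, the $\varepsilon_i$ are $N(0,1)$, and all are independent. Write $f_0=e^{\theta_0}$ and $u_0=u_{\theta_0}$.

Place $\bar O$ inside a flat torus $\mathbb T$. Let $\|\cdot\|$ be the $L^2$ norm. On $\mathbb T$, put $D=(1-\Delta)^{1/2}$ and $\|h\|_t=\|D^th\|$. Fix a compact set $\mathcal K\subset O$ with nonempty interior, and $\chi\in C_c^\infty(O)$ equal to one near $\mathcal K$. For an integer $\alpha>1+d/2$ and $R>0$, let
$$\Theta=\{\theta:\ \operatorname{supp}\theta\subset\mathcal K,\ \|\theta\|_\alpha\le R\}.$$
The prior $\Pi$ is a cut-off periodic Matérn field:
$$\theta=\chi F,\qquad F\sim N(0,D^{-2s}).$$
It does not depend on $N$. We write $\Pi_N$ for the posterior, as a law of $F$ or of $\theta$.

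### Previous results

*Priors.* Fixed log-Gaussian priors are the model of Stuart [S] and Dashti and Stuart [DS]. Vollmer [V] proved consistency for priors that are bounded in a Hölder norm. Giordano and Nickl [GN], following [MNP], treated Gaussian priors multiplied by a negative power of $N$, with link functions that exclude the exponential. They asked whether an $N$-independent prior can work, and gave a hierarchical one based on random truncation. The theory in [N] and the variational theory of Zu, Jia and Meng [ZJM] also rescale the prior. To my knowledge, consistency for a fixed Gaussian prior has remained open.

*Rates.* The best $L^2$ rate I know on general domains and Sobolev balls is $N^{-(\alpha-1)/(2\alpha+d+2)}$. It is attained by penalised least squares [NGW], by a polynomial-time estimator [W], and, up to logarithms, by variational posteriors [ZJM].

Reiß and Wang [RW] recently identified the minimax rate up to logarithms on local Hölder–Zygmund classes around the constant conductivity on the ball. I know their work only through the account in [LCH], and I claim no priority for the exponent in that setting.

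### New results

**Theorem 1 (consistency).** Let $s>3d/2+2$, and let $\theta_0\in H^{s-d/2}\cap C^{d+2}$ be supported in $\mathcal K$. Then
$$\Pi_N(\|\theta-\theta_0\|_\infty>N^{-a})\to0\quad\text{in probability}$$
for every $a$ in the nonempty interval $0<a<\frac1{10}\big(1-\frac{d(3d+10)}{2s(d+2)}\big)$.

Define
$$r_N=N^{-\frac{\alpha}{2\alpha+d+3}},\qquad r_N^*=\Big(\frac{\log N}{N}\Big)^{\frac{\alpha}{2\alpha+d+3}},\qquad I(\theta)=\int_O\frac{dx}{|\nabla u_\theta|}.$$

**Theorem 2 (optimal contraction).** Let $\alpha\ge3d+18$ and $s=\alpha+(d-1)/2$. For every $C_N\to\infty$, uniformly in $\theta_0\in\Theta$,
$$\Pi_N\big(\|f-f_0\|>C_Nr_N\sqrt{\log N}\big)\to0\quad\text{in probability}.$$
On subsets of $\Theta$ where $I$ is bounded, the factor $\sqrt{\log N}$ can be deleted. The same conclusions hold for any Gaussian measure $\hat Q$ that minimises $\mathrm{KL}(Q\|\Pi_N)$ over all Gaussian $Q$ to within $o_P(1)$.

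Call $\rho_N$ an *upper rate* if some estimator has $\|\hat f-f_0\|=O_P(\rho_N)$ uniformly on $\Theta$. Call it a *lower rate* if $\inf_{\hat f}\sup_\Theta P(\|\hat f-f_0\|\ge c\rho_N)\ge c$ for some $c>0$ and all large $N$. A *minimax rate* is both.

**Theorem 3 (minimax rates).** Let $\alpha>1+d/2$ be an integer.

(a) For all $O,g,\mathcal K,R$, the sequence $r_N$ is a lower rate and $r_N^*$ is an upper rate.

(b) If $\sup_\Theta I<\infty$, the minimax rate is $r_N$.

(c) Let $O$ be a spherical shell and $g=1$. If the interior of $\mathcal K$ meets the critical sphere of the solution for $f=1$, the minimax rate is $r_N^*$.

The hypothesis of (b) holds if $R$ is small and the solution for $f=1$ has only nondegenerate critical points, for example on a ball with constant $g$. Indeed, $\nabla u_\theta$ is then uniformly bi-Lipschitz near those points and bounded away from zero elsewhere, and $|x|^{-1}$ is locally integrable.

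Both rates are polynomially faster than $N^{-(\alpha-1)/(2\alpha+d+2)}$. Compared with [RW], Theorem 3 covers arbitrary domains, radii and critical sets, and (b) and (c) have no logarithmic gap. I do not claim that the smoothness thresholds in Theorems 1 and 2 are sharp. The prior in Theorem 2 depends on $\alpha$.

### Method

The key idea comes from [ZJM]: run the prior-mass-and-testing argument on balls of *growing* radius, using stability constants that are *polynomial* in the radius. There it gives tail bounds for variational posteriors. Here it removes the rescaling.

The exponential link is excluded in [ZJM] because their constants are then not polynomial. Lemma 1 restores polynomial growth. The sharp rate then comes from inverting a transport operator along the gradient flow. That inversion goes back to Richter [R], and it is combined with a pilot estimator for linear functionals in [LCH].

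Constants below depend only on the fixed data and on norm bounds for $\theta_0$. We use standard elliptic theory [GT], which gives in particular $u_\theta<0$ in $O$ and $\|u_\theta\|_\infty\lesssim e^{\|\theta\|_\infty}$. We also use the interpolation inequality
$$\lambda^{-t}\|w\|_t\le\delta\|w\|+C_\delta\lambda^{-t'}\|w\|_{t'}\qquad(0<t<t',\ \ \lambda,\delta>0).\tag{1}$$
Set
$$\varphi=\theta-\theta_0,\quad v=u_\theta-u_0,\quad b=f_0\nabla u_0,\quad Tw=\operatorname{div}(bw)=b\cdot\nabla w+gw .$$
For $w=f/f_0-1$, we have the exact identity
$$Tw=\operatorname{div}(f\nabla u_0)-g=-\operatorname{div}(f\nabla v).\tag{2}$$
The log-likelihood ratio is $\ell=\sum_i\varepsilon_iv(X_i)-\frac12\sum_iv(X_i)^2$.

## 2. Consistency

Put $k=d+2$ and $\mathsf d(\theta)^2=\int_O\min(1,v^2)$.

**Lemma 1 (polynomial stability).** Let $M\ge2$ and $0<\eta\le1$. Suppose that $\varphi$ is supported in $\operatorname{supp}\chi$, that $\|\varphi\|_{C^k}\le M$, and that $\|\varphi\|_\infty\ge\eta$. Then
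$$\mathsf d(\theta)^2\gtrsim\eta^2\Big(\frac{(\eta/M)^{2/k}}{\log M}\Big)^{d+4}.$$

*Proof.* Let $t=\|\varphi\|_\infty$ and $U=-u_\theta\ge0$. The Landau–Kolmogorov inequality gives $\|\nabla^j\varphi\|_\infty\lesssim t(M/t)^{j/k}$ for $j=1,2$. Let $C_0$ be a large constant, determined in Cases 2 and 3.

*Case 1: $t\le C_0\log M$.* Centre all balls at a maximiser $x_*$ of $|\varphi|$. Put $\varphi_*=\varphi(x_*)$, $\eta'=\min(t,1)\ge\eta$ and $r=c(\eta/M)^{2/k}/\log M$, with $c$ small. Since $\nabla\varphi(x_*)=0$,
$$|\nabla\varphi|+|\varphi-\varphi_*|\lesssim c\eta'\quad\text{on }B_{4r}\subset O.$$
On this ball, $f_*=e^{-\varphi_*}f$ is therefore bounded below and bounded in $C^1$. Moreover,
$$\operatorname{div}(f_*\nabla v)=e^{-\varphi_*}g-e^{\varphi-\varphi_*}(g+b\cdot\nabla\varphi)=(e^{-\varphi_*}-1)g+O(c\eta').$$
As $|e^{-\varphi_*}-1|\ge\eta'/2$, this expression has constant sign and modulus $\gtrsim\eta$. Testing it against a nonnegative bump at scale $r$ gives $\eta r^d\lesssim r^{-2}\int_{B_r}|v|$. Hence
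$$\int_{B_r}v^2\gtrsim\eta^2r^{d+4}.\tag{3}$$

It remains to insert the truncation. We have $\operatorname{div}(f_*\nabla U)=-e^{-\varphi_*}g$. Comparison on $B_{2r}$ with a multiple of $4r^2-|x-x_*|^2$ gives $\inf_{B_r}U\gtrsim r^2e^{-\varphi_*}$. The inhomogeneous Harnack inequality [GT, Theorems 8.17–8.18] then gives
$$\sup_{B_r}U\lesssim\inf_{B_r}U+r^2e^{-\varphi_*}\lesssim\inf_{B_r}U.$$
If $\inf_{B_r}U\ge1+\|u_0\|_\infty$, then $\mathsf d(\theta)^2\ge|B_r|$. Otherwise $|v|\lesssim1$ on $B_r$, and (3) proves the claim.

Now suppose $t>C_0\log M$. Take $r=c_1M^{-1/k}$, with $c_1$ small and independent of $C_0$. Then $\varphi$ oscillates by at most $t/8$ on balls of radius $2r$, and $r|\nabla\theta|\lesssim t$. It suffices to show $\mathsf d(\theta)^2\gtrsim r^{d+4}$.

*Case 2: $\min\varphi\le-t/4$.* On $B_{2r}$ around a minimiser,
$$(\Delta+\nabla\theta\cdot\nabla)U=-ge^{-\theta}\le-ce^{t/8}.$$
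The same quadratic barrier gives $U\gtrsim r^2e^{t/8}/t$ on $B_r$. For large $C_0$ this forces $|v|\ge1$ on $B_r$.

*Case 3: $\min\varphi>-t/4$.* Now $\varphi\ge t/2$ on $B_r$ around a maximiser. Since $\int f|\nabla U|^2=\int gU\lesssim\|\nabla U\|$ and $f\gtrsim e^{-t/4}$, we have $\int f|\nabla U|^2\lesssim e^{t/4}$. Poincaré's inequality gives a constant $\bar u$ with $\|u_\theta-\bar u\|_{L^2(B_r)}\lesssim e^{-t/8}$.

Testing $\operatorname{div}(f_0\nabla(u_0-\bar u))=g$ as in (3) gives $\int_{B_r}|u_0-\bar u|^2\gtrsim r^{d+4}$. Because $u_0$ is bounded, the same bound holds for $\min(1,|u_0-\bar u|^2)$. For large $C_0$, the triangle inequality for the truncated distance finishes the proof. ∎

Theorem 1 follows from the next proposition by taking $\mu$ close to $d/(4s)$.

**Proposition 2.** Under the hypotheses of Theorem 1, let $\beta<s-d/2$, $\mu>d/(4s)$ and $a>0$ satisfy $10a+\mu\frac{6d+20}{d+2}<1$. Put $M=N^\mu$. Then $\Pi_N$ gives mass $1-o_P(1)$ to
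$$\{\|\varphi\|_\infty\le N^{-a},\ \ \|\varphi\|_\beta\le CM,\ \ \ell\ge-2M^2\}.\tag{4}$$

*Proof.* We first bound the normalising constant, using a Gaussian comparison measure as in [ZJM]. Let $\Lambda=N^{1/(2s)}$. Define $Q$ from $\Pi$ by giving each Fourier coefficient of frequency at most $\Lambda$ the law $N(\theta_{0,j},1/N)$. Summing over frequencies gives
$$\mathrm{KL}(Q\|\Pi)\lesssim\Lambda^d\log N,\qquad \mathbb E_Q\|F-\theta_0\|_t^2\lesssim\Lambda^{2t+d-2s}\quad(0\le t<s-d/2).$$
The energy estimate for (2) gives $\|v\|\lesssim e^{2\|\varphi\|_\infty}\|\varphi\|$. Fernique's theorem, applied with some $t>d/2$, yields $N\,\mathbb E_Q\|v\|^2\lesssim\Lambda^d$. Hence $\int\ell\,dQ=O_P(\Lambda^d)$. By Jensen's inequality, with probability tending to one,
$$\log\int e^\ell d\Pi\ge\int\ell\,dQ-\mathrm{KL}(Q\|\Pi)\ge-M^2 .$$

It follows that a set $B$ has vanishing posterior mass if there are tests $\Psi$ with
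$$\mathbb E\Psi\to0,\qquad \mathbb E\Big[(1-\Psi)\int_Be^\ell d\Pi\Big]\le e^{-2M^2}.$$
With $\Psi=0$, this applies to $\{\ell<-2M^2\}$. By the theorems of Fubini and Fernique, it also applies to $\{\|\varphi\|_{C^k}+\|\varphi\|_\beta>CM\}$. Here we use that $F\in C^k\cap H^\beta$ almost surely.

The function $p(y)=P(|\varepsilon_1+y|>1)$ satisfies $p(y)-p(0)\gtrsim\min(1,y^2)$. Let $\Psi$ reject when the fraction of indices with $|Y_i-u_0(X_i)|>1$ exceeds $p(0)+c\delta^2$. By Hoeffding's inequality, both error probabilities are at most $e^{-c'N\delta^4}$, uniformly over $\{\mathsf d(\theta)\ge\delta\}$.

Take $\delta^2$ to be the lower bound in Lemma 1, with radius $CM$ and $\eta=N^{-a}$. Since $4(d+4)/(d+2)\le6$,
$$N\delta^4/M^2\gtrsim N^{1-10a-\mu(6d+20)/(d+2)}(\log N)^{-2d-8}\to\infty.$$
So $\{\|\varphi\|_{C^k}\le CM,\ \|\varphi\|_\infty>N^{-a}\}$ also has vanishing posterior mass. ∎

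## 3. Transport estimates

Let $\theta_0\in\Theta$. By Schauder theory, $b$ is uniformly bounded in $C^{1,\gamma}$ for some $\gamma>0$.

Let $x_t$ be the flow of $-b$ starting at $x$. Since $u_0$ decreases along it, the flow stays in $O$ for all $t\ge0$. Its Jacobian is $j_t(x)=\exp(-\int_0^tg(x_\tau)d\tau)\le e^{-g_0t}$. For $\nu\ge0$, define
$$\mathcal R_\nu y(x)=\int_0^\infty e^{-\nu t}j_t(x)\,y(x_t)\,dt .$$
Differentiating $e^{-\nu t}j_tw(x_t)$ in $t$ shows that $\mathcal R_\nu(T+\nu)w=w$ for $w\in C^1(\bar O)$. A change of variables gives
$$\int_Oj_t^2\,y(x_t)^2dx\le e^{-g_0t}\|y\|^2,\qquad\text{so}\qquad\|\mathcal R_\nu\|_{L^2\to L^2}\lesssim(1+\nu)^{-1}.\tag{5}$$

Fix a compact neighbourhood $\mathcal K'\subset O$ of $\operatorname{supp}\chi$. From now on, $\lambda$ exceeds a fixed large constant. Call an integral operator *$\lambda$-local* if its kernel $k(x,z)$ is $O(\lambda^d)$ and vanishes unless $z\in\mathcal K'$ and $|x-z|\le1/\lambda$. Such operators are uniformly bounded on $L^2$. Put
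$$J(\lambda)=\int_{\mathcal K'}\frac{dz}{\lambda^{-1}+|b(z)|}.$$

**Lemma 3.** If $\mathcal S$ is $\lambda$-local, the Hilbert–Schmidt norm satisfies
$$\|\mathcal R_\nu\mathcal S\|_{HS}^2\lesssim\frac{\lambda^{d-1}J(\lambda)}{1+\nu}.$$
Moreover, $J(\lambda)\lesssim\min(\log\lambda,I(\theta_0))$.

*Proof.* The function $y=k(\cdot,z)$ is supported in $B=B(z,1/\lambda)$ and has $\|y\|^2\lesssim\lambda^d$.

Suppose $|b(z)|\ge C/\lambda$, with $C$ large. Then $u_0$ oscillates by $O(|b(z)|/\lambda)$ on $B$. The function $t\mapsto u_0(x_t)$ is monotone, and it decreases at speed $\gtrsim|b(z)|^2$ while $x_t\in B$. So each trajectory spends total time $O(1/(\lambda|b(z)|))$ in $B$. Cauchy–Schwarz in $t$ and (5) give
$$\|\mathcal R_\nu y\|^2\lesssim\frac{\lambda^{d-1}}{(1+\nu)(\lambda^{-1}+|b(z)|)}.$$
If $|b(z)|<C/\lambda$, this bound follows directly from (5). Integrating over $z$ proves the first claim.

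The bound $J\lesssim I(\theta_0)$ is immediate. Since $\operatorname{div}b\ge g_0$ and $\nabla b$ is uniformly continuous, $\mathcal K'$ is covered by boundedly many cubes, on each of which some $\partial_lb_l\ge g_0/(2d)$. By Fubini, $|\{z\in\mathcal K':|b(z)|\le\eta\}|\lesssim\eta$. A dyadic summation gives $J(\lambda)\lesssim\log\lambda$. ∎

Let $\rho$ be a smooth tensor-product kernel supported in the unit ball. Choose its one-dimensional factors with integral one and vanishing moments of orders $1,\dots,d+2$. Let $S_\lambda$ be convolution with $\rho_\lambda=\lambda^d\rho(\lambda\,\cdot)$.

For $w$ supported in $\operatorname{supp}\chi$, we have the following identities, in which each $\mathcal S$ denotes some $\lambda$-local operator:
$$[T,S_\lambda]w=\lambda^{-1}\sum_{|\gamma|\le1}\mathcal S\,\partial^\gamma w,\tag{6}$$
$$(S_{2\lambda}-S_\lambda)w=\lambda^{-d-3}\sum_l\mathcal S\,\partial_l^{d+3}w,\tag{7}$$
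$$S_\lambda Tw=\lambda^2\mathcal Sv\quad\text{if }Tw=-\operatorname{div}(f\nabla v)\text{ and }\|f\|_{C^1}\lesssim1.\tag{8}$$
For (6), the kernels are $(b_l(x)-b_l(z))\rho_\lambda(x-z)$ and $(g(x)-g(z))\rho_\lambda(x-z)$. For (7), telescope the tensor product and integrate the one-dimensional difference $d+3$ times. For (8), integrate by parts twice.

Now write
$$w=\mathcal R_0S_\lambda Tw+\mathcal R_0[T,S_\lambda]w+(w-S_\lambda w).$$
The last two terms have norm $O(\lambda^{-1}\|w\|_1)$. By (1), for any $t>1$,
$$\|w\|\lesssim\|\mathcal R_0S_\lambda Tw\|+\lambda^{-t}\|w\|_t.\tag{9}$$
In the situation of (8), this gives
$$\|w\|\lesssim\lambda^2\|v\|+\lambda^{-t}\|w\|_t.\tag{10}$$

## 4. The linearised posterior

In Sections 4 and 5 we assume the hypotheses of Theorem 2. Put
$$K=N^{1/(2s+4)}=N^{1/(2\alpha+d+3)},\qquad m=\lfloor d/2\rfloor+1,\qquad\sigma=m+1.$$
Then $r_N=K^{-\alpha}$ and $3\le\sigma\le s/2$. Also, $f_0$ and $b$ are bounded in $C^{3\sigma+2}$.

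Let $L=\operatorname{div}(f_0\nabla\,\cdot)$ with Dirichlet conditions. Let $A=-L^{-1}T$, which is bounded on $L^2(O)$. Define
$$\ell^0=\sum_i\varepsilon_iA\varphi(X_i)-\tfrac N2\|A\varphi\|^2,\qquad d\Gamma_N\propto e^{\ell^0}d\Pi .$$
Let $\mathcal H$ be $H^s(\mathbb T)$ with the norm $\|h\|_{\mathcal H}^2=\|h\|_s^2+N\|A\chi h\|^2$. Completing the square shows that $\Gamma_N$ is the law of $F=h_0+G'+G$, where:

- $h_0$ minimises $\|h\|_s^2+N\|A(\chi h-\theta_0)\|^2$;
- $G'$ represents the functional $h\mapsto\sum_i\varepsilon_i(A\chi h)(X_i)$ in $\mathcal H$;
- $G$ is centred Gaussian with Cameron–Martin space $\mathcal H$.

The functional has variance $N\|A\chi h\|^2\le\|h\|_{\mathcal H}^2$. So the sampling covariance of $G'$ is dominated by the covariance of $G$.

Apply (10) with $w=\chi h$, $v=Aw$, $f=f_0$, $\lambda=K$ and $t=s$, and then interpolate. This gives
$$\|\chi h\|_t\lesssim K^{t-s}\|h\|_{\mathcal H}\qquad(0\le t\le s).\tag{11}$$

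**Lemma 4 (variance).** $\mathbb E\|\chi G'\|^2\le\mathbb E\|\chi G\|^2\lesssim r_N^2J(K)$.

*Proof.* The quantity $\mathbb E\|\chi G\|^2$ is the squared Hilbert–Schmidt norm of the map $h\mapsto w=\chi h$ from $\mathcal H$ to $L^2$. Decompose
$$w=S_Kw+\sum_{\lambda=K,2K,4K,\dots}(S_{2\lambda}-S_\lambda)w .$$
For $P=S_K$, take $\lambda=K$ and $\nu=0$. For $P=S_{2\lambda}-S_\lambda$, take $\nu=(\lambda/K)^{d+5}$. In both cases,
$$Pw=\mathcal R_\nu\big(PTw+[T,P]w+\nu Pw\big).$$
By (6)–(8), the bracket is a finite sum of $\lambda$-local operators applied to
$$\lambda^2Aw,\qquad\lambda^{-1}\partial^\gamma w\ \ (|\gamma|\le1),\qquad\nu\lambda^{-d-3}\partial_l^{d+3}w .$$
By (11) and $\sqrt N=K^{s+2}$, each of these has norm $\lesssim\lambda^2N^{-1/2}\|h\|_{\mathcal H}$. Lemma 3 therefore bounds the squared Hilbert–Schmidt norm of $h\mapsto Pw$ by a multiple of
$$\frac{\lambda^{d+3}J(\lambda)}{N(1+\nu)}\le\frac{K^{d+3}J(K)}N\cdot\frac K\lambda .$$
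Here we used $J(\lambda)\le(\lambda/K)J(K)$. The square roots are summable over dyadic $\lambda$, and $K^{d+3}/N=r_N^2$. ∎

The bias needs a further argument, because $\theta_0$ need not belong to $H^s$. Fix a smooth cutoff $\zeta$ that equals one near $\mathcal K$ and is supported in the interior of $\{\chi=1\}$. Define the differential operator $\mathcal P=\zeta D^{2\sigma}\zeta$.

**Lemma 5.** If $w\in H^{2s}$ is supported in $\operatorname{supp}\chi$, then $\langle Aw,A\mathcal Pw\rangle\ge-C\|w\|_{\sigma-2}^2$.

*Proof.* Put $p=L^{-1}L^{-1}Tw$, $X=\|\zeta p\|_{\sigma+2}$ and $Y=\|w\|_{\sigma-2}$. Since $\sigma\ge3$, elliptic regularity gives $\|p\|_{H^{\sigma+1}(O)}\lesssim Y$. We have
$$\langle Aw,A\mathcal Pw\rangle=\langle p,T\mathcal Pw\rangle=\langle D^{2\sigma}\zeta p,\zeta L^2p\rangle+\langle p,[T,\mathcal P]w\rangle .$$
The commutator $[\zeta,L^2]$ has order three. By Gårding's inequality for $D^{2\sigma}L^2$, the first term on the right is at least $cX^2-CXY-CY^2$.

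With $q=b\cdot\nabla\zeta$,
$$[T,\mathcal P]=\zeta\big([T,D^{2\sigma}]\zeta+D^{2\sigma}q+qD^{2\sigma}\big)+q[D^{2\sigma},\zeta].$$
The operator in parentheses has order $2\sigma$ and $C^{\sigma+2}$ coefficients. It maps $H^{\sigma-2}$ to $H^{-\sigma-2}$, so it contributes $O(XY)$. The last operator has order $2\sigma-1$ and contributes $O(Y^2)$. The total is at least $cX^2-CXY-CY^2\ge-C'Y^2$. ∎

**Lemma 6 (bias).** $\|\chi h_0-\theta_0\|\lesssim r_N$.

*Proof.* Fix $z$ with $\|z\|\le1$. Let $h\in\mathcal H$ represent the functional $\langle\chi z,\cdot\rangle$, and put $w=\chi h$. Then
$$D^{2s}h+N\chi A^*Aw=\chi z.\tag{12}$$
The normal equation for $h_0$ gives $\langle\chi h_0,z\rangle=N\langle A\theta_0,Aw\rangle$. Hence
$$\langle\theta_0-\chi h_0,z\rangle=\langle\theta_0,D^{2s}h\rangle.\tag{13}$$

From $\|h\|_{\mathcal H}^2=\langle z,w\rangle$ and (11), we get
$$\|h\|_{\mathcal H}\lesssim K^{-s},\qquad\|w\|_t\lesssim K^{t-2s}\quad(0\le t\le s).$$
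By (12), $\|h\|_{2s}\lesssim1+N\|Aw\|\lesssim K^2$. Interpolation gives $\|h\|_{s+t}\lesssim K^{t-s+2t/s}$ for $0\le t\le s$. Since $2\sigma\le s$, it follows that
$$\|h\|_{s+t-1}\lesssim K^{t-s}\qquad(0\le t\le\sigma).\tag{14}$$

Pair (12) with $\mathcal Ph=\mathcal Pw$. The commutator $[\zeta,D^{2s}]$ has order $2s-1$, so Lemma 5 yields
$$\|\zeta h\|_{s+\sigma}^2\lesssim\|h\|_{s+\sigma-1}\|\zeta h\|_{s+\sigma}+N\|w\|_{\sigma-2}^2+\|w\|_{2\sigma}.$$
The last two terms are $O(K^{2\sigma-2s})$. By (14), $\|\zeta h\|_{s+\sigma}\lesssim K^{\sigma-s}$. Interpolating with $\|\zeta h\|_s\lesssim K^{-s}$ gives $\|\zeta h\|_{s+t}\lesssim K^{t-s}$ for $0\le t\le\sigma$.

Take $t=s-\alpha=(d-1)/2$ here and in (14). Since $\theta_0=\zeta\theta_0$,
$$|\langle\theta_0,D^{2s}h\rangle|\lesssim\|\theta_0\|_\alpha\big(\|\zeta h\|_{2s-\alpha}+\|h\|_{2s-\alpha-1}\big)\lesssim K^{-\alpha}.$$
The lemma now follows from (13). ∎

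## 5. Proof of Theorem 2

Set $\beta=\alpha-1$, $\mu=d/(4\alpha)$, $M=N^\mu$ and $\kappa=(m+2)/(\beta+2)$. The assumption $\alpha\ge3d+18$ gives
$$\mu<\tfrac1{12},\qquad\kappa<\tfrac16,\qquad\tfrac{m+1}\beta<\tfrac16,\qquad\tfrac\alpha{2\alpha+d+3}>\tfrac37.\tag{15}$$
Let $\delta_N=N^{-1/3}/\log N$ and $B_N=\{\|\varphi\|_m\le\delta_N\}$. We show that both $\Pi_N$ and $\Gamma_N$ concentrate on $B_N$, and that their log-densities nearly agree there.

**Step 1: two bounds.** The space $H^m(O)$ is an algebra, and $L:H^{m+1}\cap H_0^1\to H^{m-1}$ is invertible. For small $\|\varphi\|_m$, a Neumann series therefore gives
$$\|v\|_{H^m(O)}\lesssim\|\varphi\|_m,\qquad\|v-A\varphi\|_{H^m(O)}\lesssim\|\varphi\|_m^2.\tag{16}$$
Point evaluations are uniformly bounded in the Hilbert space $H^m(O)^*$. Hence there is a random variable $V$ with $\mathbb EV^2\lesssim1$ such that, for all $y\in H^m(O)$,
$$\Big|\sum_i\varepsilon_iy(X_i)\Big|+\Big|\sum_i\Big(y(X_i)-\int_Oy\Big)\Big|\le V\sqrt N\,\|y\|_{H^m(O)}.\tag{17}$$

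**Step 2: $\Pi_N(B_N)\to1$.** Proposition 2 applies with $a=1/30$. On the set (4), interpolation and (15) give $\|\varphi\|_{m+1}\lesssim N^{-1/36+1/72}\to0$. In particular, $\|f\|_{C^1}\lesssim1$. The bound $\ell\ge-2M^2$, together with (16) and (17), gives
$$N\|v\|^2\lesssim M^2+V\sqrt N\|\varphi\|_m .$$

For $w=e^\varphi-1$ we have $|\varphi|\lesssim|w|$, and Moser's inequality gives $\|w\|_\beta\lesssim M$. Apply (1) and (10) with $\lambda=N^{1/(2\beta+4)}$:
$$\|\varphi\|_m\lesssim\lambda^{m+2}\|v\|+\lambda^{m-\beta}M\lesssim N^{(\kappa-1)/2}\Big(M+\big(V\sqrt N\|\varphi\|_m\big)^{1/2}\Big).$$
Thus $\|\varphi\|_m\lesssim N^{\mu+(\kappa-1)/2}+VN^{\kappa-1/2}$ on (4). By (15), this is $o_P(\delta_N)$.

**Step 3: $\Gamma_N(B_N)\to1$.** Lemmas 4 and 6 give
$$\mathbb E\int\|\varphi\|^2d\Gamma_N\lesssim r_N^2J(K).\tag{18}$$
Comparing $h_0$ with the Fourier truncation of $\theta_0$ at frequency $N^{1/(2s)}$ gives $\|h_0\|_s\lesssim M$. The covariances of $G$ and $G'$ are dominated by that of the prior. Hence $\mathbb E\int\|\varphi\|_\beta^2d\Gamma_N\lesssim M^2$.

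Since $\frac56\cdot\frac37-\frac16\cdot\frac1{12}>\frac13$, interpolation yields, for some $c>0$,
$$\mathbb E\int\|\varphi\|_m^2\,d\Gamma_N\lesssim N^{-2/3-c}.\tag{19}$$
Markov's inequality gives $\Gamma_N(B_N)\to1$ in probability.

**Step 4: comparison.** By (16) and (17),
$$\sup_{B_N}|\ell-\ell^0|\lesssim V\sqrt N\delta_N^2+N\delta_N^3=o_P(1).$$
With Steps 2 and 3, this shows that, in probability,
$$\frac{\int e^\ell d\Pi}{\int e^{\ell^0}d\Pi}\to1,\qquad\|\Pi_N-\Gamma_N\|_{TV}\to0.$$
On $B_N$ we have $\|f-f_0\|\lesssim\|\varphi\|$. The claims for $\Pi_N$ follow from (18), the bound on $J$ in Lemma 3, and Markov's inequality.

**Step 5: the variational posterior.** By Step 4,
$$\mathrm{KL}(\Gamma_N\|\Pi_N)=\int_{B_N^c}(\ell^0-\ell)\,d\Gamma_N+o_P(1).$$
Everywhere, $|\ell|+|\ell^0|\lesssim(N+\sum_i|\varepsilon_i|)e^{C\|\varphi\|_m}$. By (19) and Gaussian concentration, with probability tending to one,
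$$\Gamma_N(B_N^c)\le e^{-N^{c'}},\qquad\int e^{2C\|\varphi\|_m}d\Gamma_N\lesssim1.$$
Cauchy–Schwarz gives $\mathrm{KL}(\Gamma_N\|\Pi_N)=o_P(1)$. Since $\Gamma_N$ is Gaussian, also $\mathrm{KL}(\hat Q\|\Pi_N)=o_P(1)$. Pinsker's inequality completes the proof. ∎

## 6. Proof of Theorem 3

### Upper bounds

Put $\bar J=1$ in case (b), and $\bar J=\log N$ otherwise. Now let $K=(N/\bar J)^{1/(2\alpha+d+3)}$. We construct an estimator with error $O_P(K^{-\alpha})$.

Split the sample into two halves of size $n=\lfloor N/2\rfloor$. For $x$ within $1/K$ of $\mathcal K$, define
$$Z_j(f)(x)=\frac1n\sum_{i\in\text{half }j}Y_i\,\operatorname{div}\big(f\nabla[\rho_K(x-\cdot)]\big)(X_i)-S_Kg(x).$$
Set $Z_j(f)=0$ elsewhere. By (2), for $\theta\in\Theta$,
$$Z_j(f)=S_KTw+\mathcal N_jf,\qquad w=f/f_0-1,$$
where $\mathcal N_j$ is a centred random linear operator.

Split $\mathcal N_jh$ into the term containing $h\,\Delta\rho_K$ and the terms containing $\partial_lh\,\partial_l\rho_K$. Regard these as operators from $H^{\alpha-1}$ to $L^2$, acting on $h$ and on $\partial_lh$. Since $\alpha-1>d/2$, an orthonormal basis $(e_i)$ of $H^{\alpha-1}$ satisfies $\sup_z\sum_ie_i(z)^2\lesssim1$. The expected squared Hilbert–Schmidt norms are therefore $O(K^{d+4}/N)$ and $O(K^{d+2}/N)$. Hence, simultaneously for all $h$,
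$$\|\mathcal N_jh\|\le O_P(K^{-1/2})\big(K^{1-\alpha}\|h\|_{\alpha-1}+K^{-\alpha}\|h\|_\alpha\big).\tag{20}$$

*Pilot.* Let $\tilde\theta$ minimise $\|Z_1(e^\theta)\|$ over $\Theta$. Measurable minimisers exist, here and below, because $\Theta$ is compact in $C^1$. Tildes denote the objects associated with $\tilde\theta$.

Comparison with $\theta_0$ and (20) give $\|S_KT\tilde w\|=O_P(K^{1/2-\alpha})$. By (9), $\|\tilde w\|=O_P(K^{1/2-\alpha})$. Since $\alpha\ge3$, interpolation gives $\|\tilde w\|_{\alpha-5/4}=O_P(K^{-25/24})$.

As $\alpha-5/4\ge d/2+1/4$, this norm controls the $C^{1/8}$ norm. The Schauder estimate [GT, Theorem 8.33] for (2) bounds $\|\nabla\tilde v\|_\infty$ by a multiple of $\|\tilde w\|_{C^{1/8}}$. Therefore
$$\|\tilde b-b\|_\infty=o_P(1/K).\tag{21}$$

*Final estimator.* Let $\hat\theta$ minimise $\|\tilde{\mathcal R}_0Z_2(e^\theta)\|$ over $\Theta$. Put $\hat f=e^{\hat\theta}$ and $\hat w=\hat f/f_0-1$. Comparison with $\theta_0$ gives
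$$\|\tilde{\mathcal R}_0S_KT\hat w\|\le2\|\tilde{\mathcal R}_0\mathcal N_2f_0\|+C\|\mathcal N_2(\hat f-f_0)\|.$$
The kernel defining $\mathcal N_2f_0$ is $K^2$ times a $K$-local kernel. Conditionally on the first half of the sample, Lemma 3 for $\tilde\theta$ yields
$$\mathbb E\|\tilde{\mathcal R}_0\mathcal N_2f_0\|^2\lesssim K^{d+3}\bar J/N=K^{-2\alpha}.$$

Apply (9) with $\tilde T$, noting that $(\tilde T-T)\hat w=(\tilde b-b)\cdot\nabla\hat w$. By (20), (21) and (1),
$$\|\hat w\|\le O_P(K^{-\alpha})+o_P(1)\big(K^{-1}\|\hat w\|_1+K^{1-\alpha}\|\hat w\|_{\alpha-1}\big)\le O_P(K^{-\alpha})+o_P(1)\|\hat w\|.$$
Thus $\|\hat f-f_0\|=O_P(K^{-\alpha})$, uniformly on $\Theta$.

### Lower bounds

Take the reference conductivity $f_0=1$. We use a smooth chart $\Phi:[t_0,2]\times[0,1]^{d-1}\to\operatorname{int}\mathcal K$ in which
$$b=\gamma(t,y)\,t\,\partial_t,\qquad\gamma\text{ smooth and positive}.$$
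A chart with $t_0=1$ always exists by the flow-box theorem, since $\operatorname{div}b>0$ prevents $b$ from vanishing on an open set.

In case (c), $u_0$ is radial with $u_0'(r)=(r^d-r_*^d)/(dr^{d-1})$, where $r_*$ is the critical radius. Polar coordinates with $r=r_*+c't$ then give a chart with $t_0=0$.

Fix nonzero functions $\xi\in C_c^\infty(1,2)$ and $\psi\in C_c^\infty((0,1)^{d-1})$, and a large integer $K$. Let $\mathcal I$ consist of the pairs $(j,l)$ with $l\in\{0,\dots,K-1\}^{d-1}$, where $j=0$ if $t_0=1$, and $0\le j\le\log_2K$ if $t_0=0$. For $\omega\in\{0,1\}^{\mathcal I}$, put
$$q_\omega=\frac{cK^{-\alpha}}{\sqrt{|\mathcal I|}}\sum_{(j,l)\in\mathcal I}\omega_{jl}\,2^{j/2}K^{(d-1)/2}\xi(2^jt)\psi(Ky-l),\qquad w_\omega\circ\Phi=\frac{K^{-2}\Delta_yq_\omega}{\gamma\,|\det\Phi'|}.$$
The summands have disjoint supports, and $2^j\le K$. Hence
$$\|w_\omega\|_\alpha\lesssim c,\qquad\|\partial_t(tq_\omega)\|\lesssim cK^{-\alpha},\qquad\|w_\omega-w_{\omega'}\|^2\gtrsim c^2K^{-2\alpha}\frac{|\omega-\omega'|_1}{|\mathcal I|}.$$
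For small $c$, the functions $\theta_\omega=\log(1+w_\omega)$ belong to $\Theta$.

For $z\in H^2(O)$, integration by parts gives
$$|\langle Tw_\omega,z\rangle|=K^{-2}\Big|\iint\partial_t(tq_\omega)\,\Delta_y(z\circ\Phi)\,dt\,dy\Big|\lesssim cK^{-\alpha-2}\|z\|_{H^2(O)}.$$
By (2), duality and $H^2$ regularity, $\|u_{\theta_\omega}-u_0\|\lesssim cK^{-\alpha-2}$.

Choose $K$ so that $K^{2\alpha+4}|\mathcal I|\asymp N$. The Kullback–Leibler divergence of each alternative from the reference is then
$$\tfrac N2\|u_{\theta_\omega}-u_0\|^2\lesssim c^2|\mathcal I|.$$
The Varshamov–Gilbert bound supplies $2^{|\mathcal I|/8}$ vectors $\omega$ at mutual Hamming distance at least $|\mathcal I|/8$. For small $c$, Fano's method [T, Theorem 2.5] shows that $K^{-\alpha}$ is a lower rate.

If $t_0=1$, then $|\mathcal I|=K^{d-1}$ and $K^{-\alpha}\asymp r_N$. If $t_0=0$, then $|\mathcal I|\asymp K^{d-1}\log K$ and $K^{-\alpha}\asymp r_N^*$. ∎

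## References

- [DS] M. Dashti, A. M. Stuart, Uncertainty quantification and weak approximation of an elliptic inverse problem, *SIAM J. Numer. Anal.* 49 (2011).
- [GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.
- [GN] M. Giordano, R. Nickl, Consistency of Bayesian inference with Gaussian process priors in an elliptic inverse problem, *Inverse Problems* 36 (2020), 085001.
- [LCH] Y. Liu, X. Chang, Q. Hu, Minimax estimation of linear functionals in the Darcy inverse problem, arXiv:2611.01290.
- [MNP] F. Monard, R. Nickl, G. P. Paternain, Consistent inversion of noisy non-Abelian X-ray transforms, *Comm. Pure Appl. Math.* 74 (2021).
- [N] R. Nickl, *Bayesian Non-linear Statistical Inverse Problems*, EMS Press, 2023.
- [NGW] R. Nickl, S. van de Geer, S. Wang, Convergence rates for penalized least squares estimators in PDE constrained regression problems, *SIAM/ASA J. Uncertain. Quantif.* 8 (2020).
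- [RW] M. Reiß, S. Wang, work on minimax rates in the Darcy problem (2026), as reported in [LCH, Section 1].
- [R] G. R. Richter, An inverse problem for the steady state diffusion equation, *SIAM J. Appl. Math.* 41 (1981).
- [S] A. M. Stuart, Inverse problems: a Bayesian perspective, *Acta Numerica* 19 (2010).
- [T] A. B. Tsybakov, *Introduction to Nonparametric Estimation*, Springer, 2009.
- [V] S. J. Vollmer, Posterior consistency for Bayesian inverse problems through stability and regression results, *Inverse Problems* 29 (2013).
- [W] S. Wang, Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability, arXiv:2601.09007.
- [ZJM] S. Zu, J. Jia, D. Meng, Consistency of variational inference for nonlinear inverse problems of partial differential equations, arXiv preprint, 2024.
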